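\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Sharp Lieb--Thirring inequalities for hard-core Bose gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study lower bounds on the energy of $N$ repulsive bosons in terms of their one-body density $\rho$, with no assumption of diluteness. For hard spheres of diameter $a$ we show that the energy of every state is at least $\int\min\{4\pi a\rho^2,c\rho^{5/3}\}$, with a universal $c>0$. This is the Lieb--Thirring inequality of Lundholm, Portmann and Solovej with the optimal coefficient of $a\rho^2$, namely the one of Thomas--Fermi theory. We also show that the ground state energy per particle of the homogeneous hard-sphere gas exceeds $4\pi a\varrho$ at every density $\varrho$, which removes the factor $10\sqrt2$ lost in Dyson's bound of 1957. The optimal coefficient is obtained as well for hard discs, and for general repulsive radial potentials of finite range in three dimensions. The proofs rest on a sum rule for the Green functions seen by the individual particles.
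\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Cold Bose gases are routinely described by local density approximations, in which the interaction enters only through the scattering length; see \cite{PS} for the physical background. The basic ingredient is Lenz's formula \cite{Lenz}, according to which a three-dimensional gas of density $\varrho$ and scattering length $a$ has energy $4\pi a\varrho$ per particle. This formula has been justified in the dilute limit $\varrho a^3\to0$. Much less is known for a given number of particles at a given density.

In units where $\hbar=2m=1$, the Hamiltonian of $N$ particles in $\R^d$ is
\begin{equation}\label{eq:H}
H_N=\sum_{i=1}^N-\Delta_{x_i}+\sum_{1\le i<j\le N}V(x_i-x_j),\qquad V\ge0 .
\end{equation}
The main example is the hard core of diameter $a$, for which $V=+\infty$ on $\{|x|\le a\}$ and $V=0$ elsewhere. The one-body density of a normalised wave function $\Psi$ is
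\[
\rho_\Psi(x):=\sum_{i=1}^N\int_{\R^{d(N-1)}}|\Psi(x_1,\dots,x_{i-1},x,x_{i+1},\dots,x_N)|^2\prod_{j\ne i}\ud x_j .
\]
We write $E_N(\Lambda)$ for the ground state energy in a bounded open set $\Lambda$ with Dirichlet boundary conditions. We write $e(\varrho)$ for the limit of $E_N(\Lambda)/N$ along growing cubes with $N/|\Lambda|\to\varrho$. For hard cores, $\varrho$ is always below the close packing density.

For $d=3$ and an external potential $U$, Lenz's formula leads to the Thomas--Fermi functional
\begin{equation}\label{eq:TF}
\mathcal E^{\rm TF}[\rho]:=\int_{\R^3}\big(4\pi a\rho^2+U\rho\big).
\end{equation}
In the present work we ask whether this approximation is a true lower bound. For free fermions, the analogous assertion is the Lieb--Thirring conjecture: the kinetic energy inequality of \cite{LT} should hold with the Thomas--Fermi constant. For hard-sphere bosons, Lundholm, Portmann and Solovej \cite{LPS} proved that
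\begin{equation}\label{eq:LPS}
\langle\Psi,H_N\Psi\rangle\ge\int_{\R^3}\min\big\{Ka\rho_\Psi^2,\;c\rho_\Psi^{5/3}\big\}
\end{equation}
for some small constants $K,c>0$. They point out that their constants are far from optimal, and they draw the parallel with the fermionic conjecture. The homogeneous version of the question is older. Dyson \cite{Dyson} proved $e(\varrho)\ge4\pi a\varrho/(10\sqrt2)$ at all densities, whereas the correct constant, found by Lieb and Yngvason \cite{LY}, has been available only for small $\varrho a^3$.

We shall prove that \eqref{eq:LPS} holds with $K=4\pi$, which is the largest possible value, and that for hard spheres
\begin{equation}\label{eq:Lenz}
e(\varrho)>4\pi a\varrho\qquad\text{at every density }\varrho>0 .
\end{equation}
We also determine the optimal constant for hard discs and for general repulsive potentials of finite range.

Like Dyson, we freeze all particles but one. The $i$-th particle then moves among $N-1$ fixed balls of radius $a$, and we call $G_i$ the Dirichlet Green function of their complement. The reciprocal of $G_i1$, that is, of the torsion or landscape function, is a lower bound for the Dirichlet Laplacian \cite{Barta,FM,ADJMF}. The new ingredient is that the $N$ different Green functions satisfy the sum rule
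\begin{equation}\label{eq:sumrule-intro}
4\pi a\sum_{i=1}^NG_i(x_i,y)\le1\qquad\text{whenever }\min_j|y-x_j|\ge a .
\end{equation}
This reflects the fact that a Brownian path started at $y$ hits only one ball first. It controls the sum of the $N$ torsion functions in \emph{every} configuration, in the spirit of Kac's formula for mean return times \cite{Kac}. In particular, no spectral gap and no information on condensation are needed. The remaining work concerns the points $y$ inside the balls, where \eqref{eq:sumrule-intro} fails, and the spatial variation of the density.

\section{Main results}\label{sec:main}

We work under one of the following two assumptions on the interaction in \eqref{eq:H}.

\begin{itemize}
\item[($A^{\rm HC}$)] The dimension is $d\in\{2,3\}$ and $V$ is the hard core of diameter $a>0$. That is, $H_N$ is the Dirichlet Laplacian on
\[
D_N:=\{(x_1,\dots,x_N)\in\R^{dN}:\ |x_i-x_j|>a\text{ for all }i\ne j\},
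\]
with form domain $H_0^1(D_N)$.

\item[($A^{\rm FR}$)] The dimension is $d=3$ and $V:\R^3\to[0,+\infty]$ is measurable, radial, and zero for $|x|>R_0$. The form domain consists of the functions in $H^1(\R^{3N})$ with finite interaction energy. The scattering length is given by
\begin{equation}\label{eq:def-a}
4\pi a=\inf_{\omega\in\dot H^1(\R^3)}\int_{\R^3}\Big(|\nabla\omega|^2+\frac12V|1-\omega|^2\Big).
\end{equation}
\end{itemize}

By a \emph{state} we mean a normalised element of the form domain. No permutation symmetry is required, so bosonic states are included.

Our first result concerns hard spheres.

\begin{theorem}[Hard spheres]\label{thm:HS}
Assume $(A^{\rm HC})$ with $d=3$.
\begin{itemize}
\item[(i)] There is a universal constant $c>0$ such that, for every $N\ge1$ and every state $\Psi$,
\begin{equation}\label{eq:LT}
\langle\Psi,H_N\Psi\rangle\ge\int_{\R^3}\min\big\{4\pi a\rho_\Psi^2,\;c\rho_\Psi^{5/3}\big\}.
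\end{equation}
\item[(ii)] Let $\Lambda$ be a bounded open set with $D_N\cap\Lambda^N\ne\emptyset$, and let $\Lambda_{3a}$ be its open $3a$-neighbourhood. Then $|\Lambda_{3a}|>\frac{\pi}{54}Na^3$ and
\begin{equation}\label{eq:finite}
E_N(\Lambda)\ge\frac{4\pi aN^2}{|\Lambda_{3a}|-\frac{\pi}{54}Na^3}.
\end{equation}
In particular, at every density,
\begin{equation}\label{eq:alldensities}
e(\varrho)\ge\frac{4\pi a\varrho}{1-\frac{\pi}{54}\varrho a^3}.
\end{equation}
\item[(iii)] The constant $4\pi$ cannot be increased in \eqref{eq:alldensities}. It cannot be increased in \eqref{eq:LT} either, whatever the value of $c>0$.
\end{itemize}
\end{theorem}

The exponent $5/3$ in \eqref{eq:LT} is forced by scaling in the case $N=1$. We do not attempt to optimise $c$.

By a Legendre transform, \eqref{eq:LT} implies that for every external potential $U$ and every $\mu\in\R$,
\begin{equation}\label{eq:dual}
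H_N+\sum_{i=1}^NU(x_i)\ge\mu N-\int_{\R^3}\max\Big\{\frac{(\mu-U)_+^2}{16\pi a},\;C(\mu-U)_+^{5/2}\Big\},
\end{equation}
with a universal $C$. Let $\rho^{\rm TF}=(\mu-U)_+/(8\pi a)$ be the minimiser of \eqref{eq:TF} of mass $N$. If $a^3\|\rho^{\rm TF}\|_\infty$ is below a universal threshold, then the right side of \eqref{eq:dual} equals $\mathcal E^{\rm TF}[\rho^{\rm TF}]$. The Thomas--Fermi energy is then a lower bound with no error term, for any $N$ and however irregular $U$ may be. For the asymptotic validity of the Gross--Pitaevskii and Thomas--Fermi theories we refer to \cite{LSY,LSSY}.

Let us compare part (ii) with earlier bounds, setting $Y=4\pi\varrho a^3/3$. Lieb and Yngvason \cite{LY} proved $e(\varrho)\ge4\pi a\varrho(1-CY^{1/17})$ for small $Y$. The error was reduced to $O(Y^{1/2})$ by Brietzke, Fournais and Solovej \cite{BFS}. Fournais and Solovej \cite{FS1,FS2} then obtained the positive Lee--Huang--Yang correction. Their result is sharper than \eqref{eq:alldensities} as $Y\to0$, and it gives \eqref{eq:Lenz} below an unspecified density. As far as we know, Dyson's constant had not been improved over the full range of densities. Combining \eqref{eq:alldensities} with Dyson's upper bound \cite{Dyson},
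\begin{equation}\label{eq:Dyson-upper}
e(\varrho)\le4\pi a\varrho\,\frac{1+2Y^{1/3}}{(1-Y^{1/3})^2},\qquad Y<1,
\end{equation}
we get for instance $1<e(\varrho)/(4\pi a\varrho)<1.09$ at $Y=10^{-5}$. This is the typical experimental value quoted in \cite{LY}, and at this value $Y^{1/17}$ still exceeds $1/2$.

In two dimensions the inequality of \cite{LPS} reads
\[
\langle\Psi,H_N\Psi\rangle\ge K\int_{\R^2}\frac{\rho_\Psi^2}{2+\big(-\log(a\rho_\Psi^{1/2}/2)\big)_+},
\]
again with a small constant $K$. Our second result gives the optimal leading coefficient.

\begin{theorem}[Hard discs]\label{thm:HD}
Assume $(A^{\rm HC})$ with $d=2$, and let $L(s):=(-\log(a^2s))_+$.
\begin{itemize}
\item[(i)] There is a universal constant $C>0$ such that, for every $N\ge1$ and every state $\Psi$,
\begin{equation}\label{eq:LT2}
\langle\Psi,H_N\Psi\rangle\ge\int_{\R^2}\frac{4\pi\rho_\Psi^2}{L(\rho_\Psi)+C\log\big(2+L(\rho_\Psi)\big)} .
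\end{equation}
\item[(ii)] The constant $4\pi$ cannot be increased, whatever the value of $C$.
\end{itemize}
\end{theorem}

For the homogeneous planar gas, Lieb and Yngvason \cite{LY2} proved that
\begin{equation}\label{eq:Schick}
e(\varrho)=\frac{4\pi\varrho}{L(\varrho)}\,(1+o(1))\qquad\text{as }\varrho a^2\to0 .
\end{equation}
A correction of order $\log L(\varrho)$ to the denominator does occur in the next term of this expansion \cite{FGJMO}.

Our third result covers general potentials and is fully explicit.

\begin{theorem}[Repulsive potentials of finite range]\label{thm:FR}
Assume $(A^{\rm FR})$ and let $b:=\frac{2\pi}{3}aR_0^2$. For every $N\ge1$ and every state $\Psi$,
\begin{equation}\label{eq:LT-FR}
\langle\Psi,H_N\Psi\rangle\ge4\pi a\int_{\R^3}\frac{\rho_\Psi^2}{1+b\rho_\Psi}.
\end{equation}
Consequently, $E_N(\Lambda)\ge4\pi aN^2/(|\Lambda|+bN)$ for every bounded open set $\Lambda$.
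\end{theorem}

Here too the constant $4\pi$ is optimal, because $e(\varrho)=4\pi a\varrho(1+o(1))$ as $\varrho\to0$ \cite[Chapter 2]{LSSY}. Theorem \ref{thm:FR} contains the lower bound of \cite{LY} for the thermodynamic limit, and its proof takes about a page. A potential of infinite range can be treated by truncating it.

The method of \cite{LPS} combines local uncertainty and local exclusion on a family of cubes, following Lundholm and Solovej \cite{LS}. It was extended to fractional operators in \cite{LNP}. For scale-invariant interactions, K\"ogler and Nam \cite{KN} identified the limit of the optimal constant at strong coupling. For fermions, Nam \cite{Nam} obtained constants arbitrarily close to the Thomas--Fermi value at the price of a gradient error term; see also \cite{SS}. A gradient term appears in our proof as well, but we are able to absorb it without changing the leading constant.

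Theorems \ref{thm:HS}, \ref{thm:HD} and \ref{thm:FR} are proved in Sections \ref{sec:HS}, \ref{sec:HD} and \ref{sec:FR}, respectively. Appendix \ref{sec:lattice} contains a lattice version, in which no correction term is needed.

\section{Proof of Theorem \ref{thm:HS}}\label{sec:HS}

By scaling we take $a=1$. By density and Fatou's lemma we may assume that $\Psi\in C_c^\infty(D_N)$, and in part (ii) that $\Psi\in C_c^\infty(D_N\cap\Lambda^N)$. Then $\rho:=\rho_\Psi$ is smooth with compact support, and $\sqrt\rho$ is Lipschitz. The same reductions are made in Section \ref{sec:HD}.

For a configuration $X=(x_1,\dots,x_N)$, we denote by $X_i$ the configuration with $x_i$ removed. For any finite configuration $Z$ we put
\[
\Omega_Z:=\{y\in\R^d:\ \dist(y,Z)>1\},
\]
with $\dist(y,\emptyset)=+\infty$. We use the convention $0/0=0$, so that
\begin{equation}\label{eq:AMGM}
A^2/s\ge2A-s\qquad\text{for all }A,s\ge0 .
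\end{equation}

\subsection{Preliminary estimates}

We begin with the classical supersolution bound.

\begin{lemma}[Hardy inequality]\label{lem:Hardy}
Let $\Omega\subset\R^d$ be open, let $W_0\ge0$ and $W$ be locally bounded on $\Omega$, and let $u$ be Lipschitz with compact support in $\Omega$. If $\varphi>0$ is locally Lipschitz and $(-\Delta+W_0)\varphi\ge W\varphi$ weakly in $\Omega$, then
\[
\int\big(|\nabla u|^2+W_0|u|^2\big)\ge\int W|u|^2 .
\]
The same conclusion holds with $W=f/\varphi$ if $\varphi\ge0$ is locally Lipschitz and $(-\Delta+W_0)\varphi=f$, where $f\ge0$ is bounded.
\end{lemma}

\begin{proof}
Test the differential inequality with $|u|^2/\varphi$ and use
\[
\nabla\varphi\cdot\nabla(|u|^2/\varphi)=|\nabla u|^2-|\nabla u-u\nabla\varphi/\varphi|^2\le|\nabla u|^2 .
\]
For the last statement, apply this to $\varphi+\eps$ with $W=f/(\varphi+\eps)$, and let $\eps\downarrow0$.
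\end{proof}

The next lemma sets aside a fraction of the kinetic energy which depends on the local density. This fraction will control both the variation of $\rho$ and the region where $\rho$ is large.

\begin{lemma}[Localisation in the density]\label{lem:IMS}
Let $d\in\{2,3\}$, $\lambda\ge1$ and $0<\tau\le1/(2\lambda)$. Define
\begin{equation}\label{eq:sigma}
\sigma:=\min\{\rho,\tau\},\qquad\chi:=\sqrt{1-\lambda^2\sigma^2},\qquad T_\chi:=\sum_{i=1}^N\big\|\nabla_{x_i}\big(\chi(x_i)\Psi\big)\big\|_2^2 .
\end{equation}
Then
\begin{equation}\label{eq:IMS}
\langle\Psi,H_N\Psi\rangle\ge T_\chi+\lambda^2\int\sigma^2|\nabla\sqrt\rho|^2 .
\end{equation}
Moreover, with a universal constant $C$,
\begin{equation}\label{eq:high}
\int_{\{\rho>\tau\}}\rho^{1+2/d}\le C\int_{\{\rho>\tau\}}\big(|\nabla\sqrt\rho|^2+\rho\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta=\lambda\sigma$, so that $\chi^2+\zeta^2=1$. The IMS formula, applied in each variable separately, gives
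\[
\langle\Psi,H_N\Psi\rangle=T_\chi+\sum_{i=1}^N\big\|\nabla_{x_i}\big(\zeta(x_i)\Psi\big)\big\|_2^2-\int\rho\,\big(|\nabla\chi|^2+|\nabla\zeta|^2\big).
\]
By the Cauchy--Schwarz argument of Hoffmann-Ostenhof \cite{HO}, the middle term is at least $\int|\nabla(\zeta\sqrt\rho)|^2$. We also have
\[
|\nabla\chi|^2+|\nabla\zeta|^2=\frac{|\nabla\zeta|^2}{1-\zeta^2}\le2|\nabla\zeta|^2 .
\]
On $\{\rho<\tau\}$ we have $\zeta=\lambda\rho$, and therefore
\[
|\nabla(\zeta\sqrt\rho)|^2-2\rho|\nabla\zeta|^2=(9-8)\lambda^2\sigma^2|\nabla\sqrt\rho|^2 .
\]
Almost everywhere on $\{\rho\ge\tau\}$ we have $\nabla\zeta=0$, and the left side again equals $\lambda^2\sigma^2|\nabla\sqrt\rho|^2$. This proves \eqref{eq:IMS}.

Because of the hard core, $\int_Q\rho\le C$ for every unit cube $Q$. Let $\psi=(\sqrt\rho-\sqrt\tau)_+$. The Gagliardo--Nirenberg inequality on $Q$ gives
\[
\int_Q\psi^{2+4/d}\le C\Big(\int_Q\psi^2\Big)^{2/d}\int_Q\big(|\nabla\psi|^2+\psi^2\big)\le C\int_{Q\cap\{\rho>\tau\}}\big(|\nabla\sqrt\rho|^2+\rho\big).
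\]
Since $\tau\le1$, we have $\rho^{1+2/d}\le C(\psi^{2+4/d}+\rho)$ on $\{\rho>\tau\}$. Summing over a tiling by unit cubes yields \eqref{eq:high}.
\end{proof}

\subsection{Sum rule for the Green functions}

For the rest of this section $d=3$. Let $G_Z(x,y)$ be the Dirichlet Green function of $-\Delta$ on $\Omega_Z$, set equal to zero unless $x$ and $y$ lie in the same component of $\Omega_Z$. Every boundary point of $\Omega_Z$ satisfies the exterior ball condition. Hence, for $x\in\Omega_Z$, the function $G_Z(x,\cdot)$ is continuous on $\R^3\setminus\{x\}$.

We need a refinement of \eqref{eq:sumrule-intro} which records the screening of each particle by its nearest neighbour. For $r\in[0,+\infty]$ let
\[
\eta(r):=\min\{1,r^{-3}\},\qquad h(r):=1-\eta(r).
\]
Fix $X\in D_N$ and define
\[
\delta_i(y):=\dist(y,X_i),\qquad t_i:=\delta_i(x_i)>1,\qquad\Gamma_i(y):=\frac{4\pi\,G_{X_i}(x_i,y)}{h(t_i)} .
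\]

\begin{lemma}[Screening by the nearest neighbour]\label{lem:image}
For each $i$ there is a function $\Theta_i\ge0$, vanishing for $|y-x_i|\ge1$, such that
\begin{equation}\label{eq:image}
\Gamma_i(y)\le\frac1{|y-x_i|}+\Theta_i(y),\qquad\Theta_i(y)\le\frac1{|y-x_i|^2},\qquad\int_{\R^3}\Theta_i\,h(\delta_i)\le\frac{4\pi}{27}.
\end{equation}
\end{lemma}

\begin{proof}
If $N=1$ we take $\Theta_1=0$. Otherwise, choose coordinates in which $x_i=0$ and a nearest neighbour lies at $t\nu$, where $t=t_i$ and $|\nu|=1$. By domain monotonicity, $G_{X_i}$ is bounded by the Green function of the exterior of the single ball $B(t\nu,1)$. The latter is given by the method of images, so
\begin{equation}\label{eq:one-ball}
4\pi G_{X_i}(0,y)\le\Big(\frac1{|y|}-\frac1{t|y-y^*|}\Big)_+,\qquad y^*:=(t-t^{-1})\nu .
\end{equation}
The right side is positive exactly when $|y-t\nu|>1$. Dividing by $h(t)=1-t^{-3}$, we obtain the first inequality in \eqref{eq:image} with
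\[
\Theta_i(y):=\frac1{t^3-1}\Big(\frac1{|y|}-\frac{t^2}{|y-y^*|}\Big)_+ .
\]

The function $\Theta_i$ is positive on the set $B:=\{y:|y-y^*|>t^2|y|\}$. For $y\in B$ we have $(t^2-1)|y|<|y^*|$, hence $|y|<1/t<1$. For $y\in B$ we also have
\[
\Theta_i(y)=\frac{|y-y^*|-t^2|y|}{(t^3-1)\,|y|\,|y-y^*|}\le\frac{|y^*|}{(t^3-1)|y|^2}\le\frac1{|y|^2}.
\]

It remains to prove the integral bound. The set $B$ is the ball with centre $-\xi\nu$ and radius $r_0$, where
\[
\xi=\frac1{t(t^2+1)},\qquad r_0=\frac{t}{t^2+1}.
\]
Since $y^*\notin\overline B$, the function $(t^3-1)\Theta_i/(4\pi)$ is the Dirichlet Green function of $B$ with pole at $0$. In the variable $z=y+\xi\nu$, the Dirichlet problems $-\Delta u=1$ and $-\Delta u=z\cdot\nu$ on $B$ have the solutions
\[
\frac{r_0^2-|z|^2}{6}\qquad\text{and}\qquad\frac{(z\cdot\nu)(r_0^2-|z|^2)}{10},
\]
respectively. Evaluating them at $z=\xi\nu$ gives
\begin{equation}\label{eq:mass}
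\frac1{4\pi}\int\Theta_i=\frac{t+1}{6t^2(t^2+1)(t^2+t+1)}\le\frac1{9t^2(t^2+1)},\qquad\langle z\cdot\nu\rangle=\frac35\,\xi .
\end{equation}
Here $\langle\cdot\rangle$ denotes the average with respect to the probability measure proportional to $\Theta_i(y)\ud y$.

If $t^2\ge4/3$, then $9t^2(t^2+1)\ge28$, and we conclude using $h\le1$. If $t^2<4/3$, we use $r_0\le1/2$ and $t\xi\le1/2$ to get
\[
\big\langle|y-t\nu|^2\big\rangle\le r_0^2+(t+\xi)^2-\frac65\,\xi(t+\xi)\le r_0^2+t^2+\frac45\,t\xi\le\frac14+\frac43+\frac25<2 .
\]
On $B$ the right side of \eqref{eq:one-ball} is positive, so $|y-t\nu|>1$ there. Consequently $h(\delta_i(y))\le1-|y-t\nu|^{-3}$ on $B$, and Jensen's inequality gives
\[
\langle h(\delta_i)\rangle\le1-2^{-3/2}<\frac23 .
\]
Since $\int\Theta_i\le4\pi/18$ by \eqref{eq:mass}, the proof is complete.
\end{proof}

\begin{lemma}[Sum rule]\label{lem:sum}
For every $X\in D_N$ we have $\sum_{i=1}^N\Gamma_i\le1$ on $\Omega_X$.
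\end{lemma}

\begin{proof}
The sum is harmonic in $\Omega_X$, is continuous up to the boundary, and tends to zero at infinity. A boundary point $y$ satisfies $|y-x_k|=1$ for some $k$. For $i\ne k$ the point $x_k$ belongs to $X_i$, hence $\Gamma_i(y)=0$. Moreover $\Gamma_k(y)\le1$ by Lemma \ref{lem:image}. The claim follows from the maximum principle.
\end{proof}

\subsection{Estimate on the Voronoi cells}

The sum rule fails within distance $1$ of the particles. We compensate for this by damping the source of the Poisson problem near the obstacles with the factor $h$. The balance can be checked separately on each ray of each Voronoi cell, a decomposition which goes back to Dyson \cite{Dyson}. Let
\[
\gamma:=\frac{\pi}{54},\qquad k(z):=13\,|z|^{-2}\,\mathbf 1(|z|<3).
\]

\begin{lemma}\label{lem:Voronoi}
For every $X\in D_N$ there are functions $m_1,\dots,m_N$ on $\R^3$ such that
\begin{equation}\label{eq:pointwise}
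\sum_{i=1}^N\Gamma_i\,h(\delta_i)\le1-\sum_{i=1}^Nm_i\qquad\text{almost everywhere,}
\end{equation}
and
\begin{equation}\label{eq:m}
|m_i(y)|\le k(y-x_i),\qquad\int_{\R^3}m_i\ge\gamma .
\end{equation}
\end{lemma}

\begin{proof}
Let $\cV_i:=\{y:|y-x_i|\le\delta_i(y)\}$ be the Voronoi cell of $x_i$. These cells are convex, and they partition $\R^3$ up to a null set. Writing $r=|y-x_i|$, we define
\begin{equation}\label{eq:def-m}
m_i(y):=\mathbf 1(y\in\cV_i,\ r<3)\Big[\eta(r)-\frac{\eta(r)-\eta(\delta_i(y))}{r}-\Theta_i(y)\,h(\delta_i(y))\Big].
\end{equation}
For $r<3$ we have $|m_i|\le1+r^{-1}+r^{-2}\le13r^{-2}$, which is the first bound in \eqref{eq:m}.

\medskip\noindent
{\bf Pointwise bound.} Let $y\in\cV_j$ and $r=|y-x_j|>0$. Then $\delta_i(y)=r$ for all $i\ne j$, so that
\begin{align*}
\sum_i\Gamma_i(y)h(\delta_i(y))&=h(r)\sum_i\Gamma_i(y)+\Gamma_j(y)\big(h(\delta_j(y))-h(r)\big)\\
&\le h(r)+\big(r^{-1}+\Theta_j(y)\big)\big(h(\delta_j(y))-h(r)\big).
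\end{align*}
For the first term we used Lemma \ref{lem:sum} when $r>1$, and $h(r)=0$ when $r\le1$. For the second term we used Lemma \ref{lem:image} and $\delta_j(y)\ge r$. If $r<3$, the last expression is at most $1-m_j(y)$. If $r\ge3$, it is at most $h(\delta_j(y))\le1$. This proves \eqref{eq:pointwise}.

\medskip\noindent
{\bf Integral bound.} Consider a ray from $x_i$. It meets $\cV_i$ in a segment $0\le r\le R$, with $1/2<R\le+\infty$. If $R$ is finite, the endpoint is at distance $R$ from another particle. Hence in all cases $\delta_i\le2R-r$ on the segment. The first two terms of \eqref{eq:def-m}, integrated along the ray against $r^2\ud r$, therefore give at least
\[
J(R):=\int_0^{\min\{R,3\}}\Big[(r^2-r)\,\eta(r)+r\,\eta(2R-r)\Big]\ud r .
\]
We claim that $J(R)\ge1/24$, and we distinguish three cases.

If $1/2<R\le1$, then with $S=2R\in(1,2]$,
\[
J(R)=\frac{R^3}3-\int_1^S(S-u)(1-u^{-3})\ud u=\frac{S^3}{24}-\frac{(S-1)^3}{2S}.
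\]
The claim is equivalent to $S(S^2+S+1)\ge12(S-1)^2$. This holds because the left side is at least $3S^2$, while $S-1\le S/2$.

If $1\le R\le3$, then
\[
J(R)=-\frac16+\Big(\log R-1+\frac1R\Big)+\frac1{4R}\ge\log\frac54-\frac16>\frac1{24},
\]
the minimum being attained at $R=5/4$.

If $R\ge3$, we drop the term $r\eta(2R-r)$ and find $J(R)\ge\log3-5/6>1/24$.

Integrating over all directions and using the last bound in \eqref{eq:image}, we conclude that
\[
\int m_i\ge\frac{4\pi}{24}-\frac{4\pi}{27}=\gamma .\qedhere
\]
\end{proof}

\subsection{Energy lower bound at all densities}

Let $F\ge0$ be bounded and measurable, with compact support. For a configuration $Z$ of $N-1$ points, define
\[
f_Z(y):=F(y)\,h(\dist(y,Z)),\qquad\varphi_Z(x):=\int G_Z(x,y)f_Z(y)\ud y .
\]
Then $\varphi_Z\ge0$ is of class $C^1$ in $\Omega_Z$ and solves $-\Delta\varphi_Z=f_Z$ there. It is jointly measurable in $(x,Z)$, as one sees from its Feynman--Kac representation. The same remark applies to the analogous functions in the next two sections. For $X\in D_N$ let
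\[
s_i(X):=\frac{4\pi\,\varphi_{X_i}(x_i)}{h(t_i)}=\int F\,\Gamma_i\,h(\delta_i).
\]

For fixed $X_i$, the function $x_i\mapsto\Psi(X)$ has compact support in $\Omega_{X_i}$. We apply Lemma \ref{lem:Hardy} in this variable and then integrate over $X_i$. Since $f_{X_i}(x_i)=F(x_i)h(t_i)$, we obtain, for any bounded real Lipschitz function $\chi$,
\begin{equation}\label{eq:key1}
\big\|\nabla_{x_i}\big(\chi(x_i)\Psi\big)\big\|_2^2\ge4\pi\int_{D_N}\frac{\chi(x_i)^2F(x_i)}{s_i(X)}\,|\Psi(X)|^2\ud X .
\end{equation}
On the other hand, integrating \eqref{eq:pointwise} against $F$ gives
\begin{equation}\label{eq:key2}
\sum_{i=1}^Ns_i(X)\le\int F-\sum_{i=1}^N\int Fm_i\qquad\text{for every }X\in D_N .
\end{equation}

To prove part (ii), take $\chi=1$ and let $F$ be the indicator function of $\Lambda_3$. For $X\in D_N\cap\Lambda^N$ we have $F(x_i)=1$ and $s_i(X)>0$. By \eqref{eq:m} we also have $\int Fm_i=\int m_i\ge\gamma$. Thus $0<\sum_is_i\le|\Lambda_3|-\gamma N$, and the Cauchy--Schwarz inequality gives
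\[
\sum_{i=1}^N\frac1{s_i(X)}\ge\frac{N^2}{|\Lambda_3|-\gamma N}.
\]
Summing \eqref{eq:key1} over $i$ proves \eqref{eq:finite}. The bound \eqref{eq:alldensities} follows by taking the thermodynamic limit.

\subsection{Lieb--Thirring bound}

We now prove part (i). Let $\sigma$, $\chi$ and $T_\chi$ be as in \eqref{eq:sigma}, with universal constants $\lambda$ and $\tau$ to be chosen below, and take $F=\sigma^2$. By \eqref{eq:m},
\[
\int Fm_i\ge\gamma\,\sigma(x_i)^2-D(x_i),\qquad D(x):=\int k(z)\,\big|\sigma(x+z)^2-\sigma(x)^2\big|\ud z .
\]
We combine this with \eqref{eq:key1}, \eqref{eq:AMGM} and \eqref{eq:key2}. Using also $\chi\ge1-\lambda^2\sigma^2$ and $\sigma\le\tau$, we find
\begin{equation}\label{eq:Tchi}
\begin{split}
\frac{T_\chi}{4\pi}&\ge\int\big(2\chi\sigma\rho-\sigma^2+\gamma\sigma^2\rho-D\rho\big)\\
&\ge\int\Big(\sigma\rho+\sigma(\rho-\sigma)+(\gamma-2\lambda^2\tau)\sigma^2\rho-D\rho\Big).
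\end{split}
\end{equation}

\medskip\noindent
{\bf Estimate of the error term.} We split $\rho=(\rho-\sigma)+\sigma$. We have $D\le\|k\|_1\tau^2$, and $\sigma=\tau$ wherever $\rho>\sigma$. Hence
\begin{equation}\label{eq:D1}
\int D\,(\rho-\sigma)\le\|k\|_1\,\tau\int\sigma(\rho-\sigma).
\end{equation}
Next, for $u,v\ge0$, the mean value theorem applied to $s\mapsto s^{4/3}$ gives
\[
u\,|u^2-v^2|\le\tfrac43\,(u^{3/2}+v^{3/2})\,|u^{3/2}-v^{3/2}| .
\]
We use this with $u=\sigma(x)$ and $v=\sigma(x+z)$, and apply the Cauchy--Schwarz inequality in $x$. For $|z|<3$ we have
\[
\|\sigma^{3/2}(\cdot+z)-\sigma^{3/2}\|_2\le3\|\nabla\sigma^{3/2}\|_2\le9\|\sigma\nabla\sqrt\rho\|_2 .
\]
Therefore
\begin{equation}\label{eq:D2}
\int D\sigma\le24\|k\|_1\,\|\sigma^{3/2}\|_2\,\|\sigma\nabla\sqrt\rho\|_2\le\frac\gamma2\int\sigma^2\rho+C_1\int\sigma^2|\nabla\sqrt\rho|^2,
\end{equation}
where $C_1:=288\|k\|_1^2/\gamma$.

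\medskip\noindent
{\bf Conclusion.} We first fix $\lambda^2=4\pi C_1+1$. We then choose $\tau>0$ so small that
\[
2\lambda\tau\le1,\qquad4\lambda^2\tau\le\gamma,\qquad\|k\|_1\tau\le1 .
\]
Inserting \eqref{eq:D1} and \eqref{eq:D2} into \eqref{eq:Tchi} gives
\[
T_\chi\ge4\pi\int\sigma\rho-4\pi C_1\int\sigma^2|\nabla\sqrt\rho|^2 .
\]
Together with \eqref{eq:IMS}, this yields
\begin{align*}
\langle\Psi,H_N\Psi\rangle&\ge4\pi\int\sigma\rho+\int\sigma^2|\nabla\sqrt\rho|^2\\
&\ge4\pi\int_{\{\rho\le\tau\}}\rho^2+\tau^2\int_{\{\rho>\tau\}}\big(\rho+|\nabla\sqrt\rho|^2\big).
\end{align*}
By \eqref{eq:high}, the last term is at least $c\int_{\{\rho>\tau\}}\rho^{5/3}$, with a universal $c>0$. This proves \eqref{eq:LT}.

\subsection{Optimality of the constant}

The optimality in \eqref{eq:alldensities} is immediate from \eqref{eq:Dyson-upper}. Suppose that \eqref{eq:LPS} holds with constants $K,c>0$. Note that
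\[
\sup_{s\ge0}\big(2K\varrho s-cs^{5/3}\big)=O(\varrho^{5/2})\qquad\text{as }\varrho\to0 .
\]
Hence, for all sufficiently small $\varrho$,
\[
\min\{Ks^2,cs^{5/3}\}\ge2K\varrho s-K\varrho^2\qquad\text{for all }s\ge0 .
\]
Integrating this over a cube of volume $N/\varrho$ and letting $N\to\infty$, we get $e(\varrho)\ge K\varrho$ for small $\varrho$. Now \eqref{eq:Dyson-upper} forces $K\le4\pi$. This completes the proof of Theorem \ref{thm:HS}. \qed

\section{Proof of Theorem \ref{thm:HD}}\label{sec:HD}

In the plane the Laplacian has no positive Green function, so we add a mass term. The appropriate mass depends on the local density. We can afford this because the sum rule survives when each particle uses its own mass.

Recall that $a=1$. Let $n_0$ be a sufficiently large universal integer. For $s>0$ define
\[
\ell(s):=\max\{n_0,-\log s\},\qquad\alpha(s):=\frac{s}{\ell(s)^2},\qquad p(s):=\frac{4\pi}{\ell(s)+4\log\ell(s)},
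\]
and put $p(0)=0$. The functions $\alpha$ and $p$ are nondecreasing, and they satisfy $\alpha(s)\le s$ and $p(s)\le1$. For integers $n\ge n_0$ let
\[
\kappa_n:=\sqrt{\alpha(e^{-n})}=\frac{e^{-n/2}}{n},\qquad\beta_n:=\frac{2\pi}{K_0(\kappa_n)},
\]
where $K_0$ is the modified Bessel function. We use the standard facts that $0\le-zK_0'(z)\le1$ for $z>0$, and that $K_0(z)=-\log z+O(1)$ as $z\to0$. In particular $K_0(\kappa_n)\ge1$, and
\begin{equation}\label{eq:beta}
\frac{4\pi}{\beta_n}=n+2\log n+O(1).
\end{equation}

\subsection{Sum rule with different masses}

Let $G_Z^n$ be the Dirichlet Green function of $-\Delta+\kappa_n^2$ on $\Omega_Z$, extended by zero. Let $w(z):=(-\log|z|)_+$, so that $\|w\|_1=\pi/2$.

\begin{lemma}\label{lem:sum2}
For every $X\in D_N$, all integers $n_1,\dots,n_N\ge n_0$, and all $y\notin\{x_1,\dots,x_N\}$,
\[
\sum_{i=1}^N\beta_{n_i}G_{X_i}^{n_i}(x_i,y)\le1+\sum_{i=1}^Nw(y-x_i).
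\]
\end{lemma}

\begin{proof}
Suppose that $r=|y-x_j|\le1$ for some $j$. Then only the $j$-th term on the left can be nonzero. By comparison with the free Green function, this term is at most
\[
\frac{K_0(\kappa_{n_j}r)}{K_0(\kappa_{n_j})}\le1-\log r .
\]
This proves the claim outside $\Omega_X$, and it shows that the left side is at most $1$ on $\partial\Omega_X$. In $\Omega_X$ each term is subharmonic, is continuous up to the boundary, and tends to zero at infinity. The maximum principle concludes the proof.
\end{proof}

We shall also use the following observation, valid in any dimension. Let $w\ge0$ be even and integrable, and let $f$ be a bounded nondecreasing function of $\rho$ which vanishes where $\rho=0$. Then
\begin{equation}\label{eq:rearr}
\int\rho\,(w*f)\le\|w\|_1\int\rho f .
\end{equation}
Indeed, the right side minus the left side equals
\[
\frac12\iint w(x-y)\big(\rho(x)-\rho(y)\big)\big(f(x)-f(y)\big)\ud x\ud y\ge0 .
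\]

\subsection{Energy lower bound}

We apply Lemma \ref{lem:IMS} with $\lambda=1$ and $\tau=e^{-n_0}$, and we set
\[
P:=p(\sigma/2),\qquad f:=\sigma^2P .
\]

\medskip\noindent
{\bf Supersolution.} Fix an integer $M>2n_0$. For a configuration $Z$ of $N-1$ points, define
\[
\varphi_Z^n:=e^{-n}+\int G_Z^n(\cdot,y)f(y)\ud y,\qquad\varphi_Z:=\min_{n_0\le n\le M}\varphi_Z^n .
\]
Since $\varphi_Z^n\ge e^{-n}$, we have $\kappa_n^2\le\alpha(\varphi_Z^n)$. Hence each $\varphi=\varphi_Z^n$ satisfies
\[
-\Delta\varphi\ge f-\alpha(\varphi)\,\varphi\qquad\text{in }\Omega_Z .
\]
By Kato's inequality, the minimum $\varphi_Z$ satisfies the same inequality weakly. It is positive and locally Lipschitz. With $s_i:=\varphi_{X_i}(x_i)$, Lemma \ref{lem:Hardy} and $\chi\le1$ therefore give
\begin{equation}\label{eq:Hardy2}
T_\chi\ge\sum_{i=1}^N\int_{D_N}\Big(\frac{\chi(x_i)^2f(x_i)}{s_i}-\alpha(s_i)\Big)|\Psi|^2 .
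\end{equation}

\medskip\noindent
{\bf Use of the sum rule.} Let
\[
q_i:=\max_{n_0\le n\le M}\beta_n\big(\varphi_{X_i}^n(x_i)-e^{-n}\big)\ge0 .
\]
Integrating the inequality of Lemma \ref{lem:sum2} against $f$, we obtain
\begin{equation}\label{eq:q-sum}
\sum_{i=1}^Nq_i\le\int f+\sum_{i=1}^N(w*f)(x_i).
\end{equation}
We claim that
\begin{equation}\label{eq:q-lower}
q_i-\alpha(s_i)\ge s_i\,p(s_i)-2e^{-M/2}.
\end{equation}
To see this, write $\ell=\ell(s_i)$ and let $n=\lceil\ell+\log\ell\rceil$, so that $e^{-n}\le s_i/\ell$. If $n\le M$, then $q_i\ge\beta_n(s_i-e^{-n})$. By \eqref{eq:beta}, and since $n_0$ is large,
\[
q_i-\alpha(s_i)\ge s_i\Big(\beta_n\Big(1-\frac1\ell\Big)-\frac1{\ell^2}\Big)=\frac{4\pi s_i}{\ell+3\log\ell+O(1)}\ge s_i\,p(s_i).
\]
If $n>M$, then $\ell>M/2>n_0$, and hence $s_i<e^{-M/2}$. In this case \eqref{eq:q-lower} follows from $q_i\ge0$ and $\alpha(s)+sp(s)\le2s$.

Next, at every point and for every $s>0$,
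\begin{equation}\label{eq:opt2}
\frac{\chi^2\sigma^2P}{s}+s\,p(s)\ge2\chi^2\sigma P .
\end{equation}
Indeed, if $s\le\sigma/2$, the first term alone suffices. If $s>\sigma/2$, then $p(s)\ge P$, and we use \eqref{eq:AMGM} and $\chi\ge\chi^2$.

\medskip\noindent
{\bf Conclusion.} We insert \eqref{eq:q-lower}, \eqref{eq:opt2} and \eqref{eq:q-sum} into \eqref{eq:Hardy2}, and let $M\to\infty$ at fixed $N$. This gives
\[
T_\chi\ge\int\big(2\chi^2\sigma P\rho-f-\rho\,(w*f)\big).
\]
Using \eqref{eq:rearr}, the bound $f\le\sigma\rho P$, and $\sigma\le1/5$, we find
\[
T_\chi\ge\int\sigma\rho P\Big(1-2\sigma^2-\frac\pi2\sigma\Big)\ge\int\sigma\rho P\,(1-2\sigma).
\]
On $\{0<\rho\le\tau\}$ we have $\ell(\sigma/2)=L(\rho)+\log2$. Hence, as $n_0$ is large, the last integrand is at least $4\pi\rho^2/(L(\rho)+5\log L(\rho))$ there. On $\{\rho>\tau\}$ it is a fixed positive multiple of $\rho$. Therefore \eqref{eq:IMS} and \eqref{eq:high} imply
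\[
\langle\Psi,H_N\Psi\rangle\ge\int_{\{\rho\le\tau\}}\frac{4\pi\rho^2}{L(\rho)+5\log L(\rho)}+c\int_{\{\rho>\tau\}}\rho^2,
\]
with a universal $c>0$. This proves \eqref{eq:LT2}, with $C=\max\{5,4\pi/(c\log2)\}$.

\subsection{Optimality of the constant}

Suppose that \eqref{eq:LT2} holds with $K$ in place of $4\pi$, for some $C$. Let $\Psi$ be a state in a square of area $N/\varrho$, and let $0<\eps<1$. The set $\{\rho_\Psi\ge\eps\varrho\}$ carries mass at least $(1-\eps)N$, and $L(\rho_\Psi)\le L(\eps\varrho)$ on this set. By the Cauchy--Schwarz inequality,
\[
e(\varrho)\ge\frac{K(1-\eps)^2\varrho}{L(\eps\varrho)+C\log(2+L(\eps\varrho))}.
\]
We compare this with \eqref{eq:Schick} as $\varrho\to0$, and then let $\eps\to0$. The result is $K\le4\pi$. \qed

\section{Proof of Theorem \ref{thm:FR}}\label{sec:FR}

We may assume that $a>0$. It suffices to treat bounded potentials. Indeed, the truncations $V_n=\min\{V,n\}$ lower the energy, and their scattering lengths satisfy $a_n\le a$. The corresponding minimisers in \eqref{eq:def-a} are bounded in $\dot H^1(\R^3)$, so they converge weakly and almost everywhere along a subsequence. Lower semicontinuity and Fatou's lemma then give $a_n\to a$. For bounded $V$ we may further assume that $\Psi\in C_c^\infty(\R^{3N})$. We write $\rho=\rho_\Psi$.

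\medskip\noindent
{\bf Scattering solution.} The minimiser $\omega$ in \eqref{eq:def-a} is radial and satisfies $0\le\omega\le1$. With $g:=\frac12V(1-\omega)\ge0$, one has $\omega=g*(4\pi|\cdot|)^{-1}$ and $\int g=4\pi a$; see \cite[Appendix C]{LSSY}. By Newton's theorem,
\[
w(x):=\frac a{|x|}-\omega(x)=\frac1{4\pi}\int g(z)\Big(\frac1{|x|}-\frac1{|z|}\Big)_+\ud z .
\]
Thus $w\ge0$ has compact support, and
\begin{equation}\label{eq:w}
-\Delta w=4\pi a\,\delta_0-g,\qquad\int w=\frac16\int g(z)|z|^2\ud z\le b .
\end{equation}

\medskip\noindent
{\bf Sum rule.} For a configuration $Z$, counted with multiplicity, let
\[
A_Z:=-\Delta+\frac12\sum_{z\in Z}V(\cdot-z).
\]
Then $H_N=\sum_iA_{X_i}$, where $A_{X_i}$ acts on the variable $x_i$. For bounded $f\ge0$ with compact support, let $A_Z^{-1}f$ be the solution of $A_Zu=f$ that vanishes at infinity. It lies in $W^{2,q}_{\rm loc}$ for all $q<\infty$, and it satisfies $0\le A_Z^{-1}f\le(-\Delta)^{-1}f$. The operator $A_Z^{-1}$ is symmetric.

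Fix $X$, and denote by $V_i$, $g_i$, $\omega_i$ the translates of $V$, $g$, $\omega$ by $x_i$. The function $u_i:=A_{X_i}^{-1}g_i$ satisfies $u_i\le\omega_i$. Therefore
\[
A_Xu_i=g_i+\tfrac12V_iu_i\le\tfrac12V_i(1-\omega_i)+\tfrac12V_i\omega_i=\tfrac12V_i .
\]
Summing over $i$ gives $A_X(\sum_iu_i-1)\le0$. The positive part of $\sum_iu_i-1$ has compact support. Testing the inequality against it shows that this positive part vanishes, that is,
\begin{equation}\label{eq:sum3}
\sum_{i=1}^Nu_i\le1 .
\end{equation}

\medskip\noindent
{\bf Conclusion.} Let $f:=\rho^2/(1+b\rho)^2$, and define
\[
\varphi_i:=A_{X_i}^{-1}f,\qquad s_i:=4\pi a\,\varphi_i(x_i).
\]
Since $-\Delta\varphi_i\le f$, it follows from \eqref{eq:w} and the symmetry of $A_{X_i}^{-1}$ that
\[
s_i=\int g_i\varphi_i+\int w(y-x_i)(-\Delta\varphi_i)(y)\ud y\le\int fu_i+(w*f)(x_i).
\]
By \eqref{eq:sum3},
\[
\sum_{i=1}^Ns_i\le\int f+\sum_{i=1}^N(w*f)(x_i).
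\]
Lemma \ref{lem:Hardy}, together with \eqref{eq:AMGM} and \eqref{eq:rearr}, now gives
\begin{align*}
\langle\Psi,H_N\Psi\rangle&\ge4\pi a\sum_{i=1}^N\int\frac{f(x_i)}{s_i}\,|\Psi|^2\ge4\pi a\int\Big(2\sqrt f\,\rho-f-\rho\,(w*f)\Big)\\
&\ge4\pi a\int\Big(2\sqrt f\,\rho-(1+b\rho)f\Big)=4\pi a\int\frac{\rho^2}{1+b\rho}.
\end{align*}
This is \eqref{eq:LT-FR}. The bound on $E_N(\Lambda)$ follows from Jensen's inequality, since $s\mapsto s^2/(1+bs)$ is convex. \qed

\appendix

\section{The lattice gas}\label{sec:lattice}

Consider \eqref{eq:H} on $\ell^2((\Z^3)^N)$, with
\[
-\Delta u(x)=\sum_{|y-x|=1}\big(u(x)-u(y)\big),\qquad V=v\,\delta_0,\quad v>0 .
\]
This is the Bose--Hubbard model. Its scattering length is given by $4\pi a=(2/v+G_0)^{-1}$, where $G_0=(-\Delta)^{-1}(0,0)$. Lenz's formula was established in the dilute limit, on general Bravais lattices, by Mokrza\'nski, Napi\'orkowski and Wojtkiewicz \cite{MNW}. The argument of Section \ref{sec:FR} gives the lower bound at all densities and with no error term.

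\begin{proposition}
For every $N\ge1$ and every normalised $\Psi\in\ell^2((\Z^3)^N)$,
\[
\langle\Psi,H_N\Psi\rangle\ge4\pi a\sum_{x\in\Z^3}\rho_\Psi(x)^2 .
\]
\end{proposition}

\begin{proof}
We may assume that $\Psi$ has finite support. Define $A_Z$ as in Section \ref{sec:FR}, and let $u_i:=4\pi a\,A_{X_i}^{-1}\delta_{x_i}$. Then $u_i(x_i)\le4\pi aG_0$, hence
\[
A_Xu_i\le4\pi a\Big(1+\frac v2G_0\Big)\delta_{x_i}=\frac v2\,\delta_{x_i}.
\]
As before, this implies $\sum_iu_i\le1$. Let $f=\rho_\Psi^2$ and
\[
s_i:=4\pi a\,(A_{X_i}^{-1}f)(x_i)=\sum_yf(y)u_i(y),
\]
so that $\sum_is_i\le\sum_yf(y)$. Lemma \ref{lem:Hardy} remains valid on the lattice, because for $\varphi>0$
\[
\big(\varphi(x)-\varphi(y)\big)\Big(\frac{|u(x)|^2}{\varphi(x)}-\frac{|u(y)|^2}{\varphi(y)}\Big)\le|u(x)-u(y)|^2 .
\]
Together with \eqref{eq:AMGM}, it gives
\[
\langle\Psi,H_N\Psi\rangle\ge4\pi a\sum_x\Big(2\sqrt{f(x)}\,\rho_\Psi(x)-f(x)\Big)=4\pi a\sum_x\rho_\Psi(x)^2 .\qedhere
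\]
\end{proof}

\end{document}
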